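\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,22cm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Nc}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Gaussian limit of pinned interfaces]{Gaussian scaling limit of pinned elastic interfaces above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

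\begin{document}

\begin{abstract}
We study the ground state of a $d$-dimensional elastic interface in a Gaussian random potential, also known as a harmonic minimal surface in random environment. For every $d\ge5$ and every strength of the disorder, we prove that the stationary ground state rescales to the Gaussian bi-Laplacian field, as predicted by Larkin's random force approximation. The amplitude is strictly smaller than its perturbative value. The covariance of the disorder is subject to a subadditivity condition, which holds for standard random-bond and random-field environments. In the random-field case we also obtain the limit in boxes with zero boundary values. The energy is not convex, and the ground state moves by avalanches. The proof rests on a superharmonicity property of sums over avalanches, which implies in particular that the pinning forces at distinct sites are negatively correlated.
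\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Let $(F_x)_{x\in\Z^d}$ be independent copies of a centered stationary process on $\R$, and set $\eta_x(u):=-\int_0^uF_x$. An interface $\phi:\Z^d\to\R$ has the formal energy
\begin{equation}\label{eq:H}
H(\phi)=\frac12\sum_{x\sim y}(\phi_x-\phi_y)^2+\sum_x\eta_x(\phi_x),
\end{equation}
where the first sum runs over the edges of $\Z^d$. This is the basic model for domain walls in disordered magnets and for other pinned elastic systems~\cite{Wiese}. We are interested in the large-scale fluctuations of its minimizers. With $(A\phi)_x:=\sum_{y\sim x}(\phi_x-\phi_y)$, they satisfy
\begin{equation}\label{eq:EL}
A\phi=f,\qquad f_x:=F_x(\phi_x),
\end{equation}
and we call $f$ the pinning force.

Larkin~\cite{Larkin} proposed to neglect the dependence of $F_x$ on the height. The force is then i.i.d., and for $d\ge5$ the rescaled interface $L^{\frac{d-4}2}\phi(L\cdot)$ converges to a multiple of $(-\triangle)^{-1}\mathcal W$, where $\mathcal W$ is white noise. This is the bi-Laplacian field, or continuum membrane model. Formal perturbation theory reproduces Larkin's answer to all orders~\cite{EL}. It ignores the existence of many local minima, however, and it gives wrong exponents for $d<4$. The renormalization group predicts that $4$ is the upper critical dimension and that the Larkin picture is correct above it~\cite{Fisher,BF,Wiese}.

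The rigorous study of~\eqref{eq:H} in general dimension was started by Dembin, Elboim, Hadas, and Peled~\cite{DEHP}; see~\cite{DEP} for fractional Brownian potentials. For short-range disorder, they proved that the surface is delocalized if $d\le4$ and localized if $d\ge5$. In the latter case they bounded its average over a box of size $L$ by $O(L^{\frac{4-d}4})$, which is the square root of the predicted size. The scaling limit and the rate of decay of correlations are among the open questions of~\cite{DEHP}. To our knowledge, no scaling limit has been obtained in dimension $d\ge5$ for a non-convex potential, even at weak disorder. Related results concern convex energies, such as gradient models with a linear random field~\cite{DHP,Dario} and the non-Gaussian membrane model~\cite{Thoma}, or the limit of infinite codimension~\cite{MP,BBM,BK}.

By~\eqref{eq:EL}, the task is to show that $f$ behaves like white noise on large scales. The force thus has the role of the homogenization commutator in~\cite{DGO,DO}: it is an almost local field from which a long-range field is recovered through a deterministic operator. In homogenization, as for convex gradient models~\cite{NS}, one exploits the ellipticity of the linearized equation. No such tool is available here. However weak the disorder is, the ground state responds to an external force by jumps, called shocks or avalanches, and an avalanche could a priori be large enough to change a macroscopic average by its standard deviation. We therefore work directly with the avalanches. An exact identity for the way in which they merge provides a sign, and this sign yields both summable correlations and the absence of macroscopic avalanches.

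\subsection{Main results}
Let $d\ge5$, and let the processes $F_x$ be Gaussian with covariance $K(u):=\E[F_x(0)F_x(u)]$, where $K(0)>0$. Set $h(u):=\int_0^uK$. We assume throughout:
\begin{enumerate}[(H1)]
\item $K$ is Lipschitz continuous and tends to $0$ at infinity;
\item $h$ is subadditive on $[0,\infty)$, that is,
\[T(\alpha,\beta):=h(\alpha)+h(\beta)-h(\alpha+\beta)\ge0\qquad\text{for all $\alpha,\beta\ge0$}.\]
\end{enumerate}
Both conditions are invariant under $F\mapsto\lambda F$, so no smallness is involved. Condition~(H2) holds as soon as $h(u)/u$ is nonincreasing on $(0,\infty)$. There are two main classes of examples.
\begin{enumerate}[$\bullet$]
\item \emph{Random-bond disorder.} Up to an irrelevant additive constant, $\eta_x$ is stationary with covariance $R$, so that $h=-R'$. Then (H2) holds if $R(u)$ is a convex function of $u^2$. This covers $R(u)=e^{-u^2}$ and $R(u)=(1+u^2)^{-\gamma}$, $\gamma>0$. It also covers the smoothed white noise of~\cite{DEHP} with the tent $\sqrt{3/2}\,(1-|u|)_+$ as bump function. Indeed, $h(u)$ then equals $3u-\frac94u^2$ on $[0,1]$ and $\frac34(2-u)_+^2$ on $[1,\infty)$.
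\item \emph{Random-field disorder.} The covariance $K$ is nonincreasing on $[0,\infty)$, so that $h$ is concave there. Examples are $K(u)=e^{-u^2}$ and $K(u)=e^{-|u|}$.
\end{enumerate}

For a finite set $\Lambda\subset\Z^d$, let $\phi^\Lambda$ be the minimizer of~\eqref{eq:H} among functions vanishing outside $\Lambda$, and set $Q_L:=\{-L,\ldots,L\}^d$. A \emph{stationary ground state} is a random field $\phi$, coupled with $F$, such that the law of $(F,\phi)$ is invariant under lattice translations, $\E[\phi_0^2]<\infty$, and almost surely no change of $\phi$ on a finite set lowers the energy. We call it \emph{centered} if its averages over $Q_L$ tend to $0$ almost surely.

\begin{theor}\label{th:main}
Let $d\ge5$ and assume {\rm(H1)--(H2)}.
\begin{enumerate}[(i)]
\item \emph{Thermodynamic limit:} There is a unique centered stationary ground state $\phi$. It is a translation-covariant measurable function of $F$, and for all $1\le p<\infty$,
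\[\lim_{L\uparrow\infty}\frac1{|Q_L|}\sum_{x\in Q_L}\E\big[|\phi_x^{Q_L}-\phi_x|^p\big]=0.\]
\item \emph{Covariance structure:} The force $f=A\phi$ satisfies $\E[f_0f_x]\le0$ for all $x\ne0$. The series $\sigma^2:=\sum_x\E[f_0f_x]$ converges, $0<\sigma^2<K(0)$, and
\[\lim_{|x|\uparrow\infty}|x|^{d-4}\,\E[\phi_0\phi_x]=\sigma^2c_d,\qquad c_d:=\frac{\Gamma(\frac d2-2)}{16\pi^{d/2}}.\]
\item \emph{Gaussian scaling limit:} For all $J\in C_c^\infty(\R^d)$, as $L\uparrow\infty$,
\[L^{-\frac d2-2}\sum_{x\in\Z^d}J(\tfrac xL)\,\phi_x\ \xrightarrow{\ \rm law\ }\ \Nc\Big(0,\,\sigma^2\|(-\triangle)^{-1}J\|_{L^2(\R^d)}^2\Big).\]
\end{enumerate}
\end{theor}

Item~(iii) is the main point. By linearity in $J$, it states that $L^{\frac{d-4}2}\phi(L\cdot)$ converges to $\sigma(-\triangle)^{-1}\mathcal W$ in the sense of finite-dimensional distributions. Larkin's approximation thus gives the right limit, although the amplitude $K(0)$ that it predicts is never the right one. For random-field disorder we can also take the volume and the scale of observation to infinity together.

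\begin{theor}\label{th:box}
Let $d\ge5$, assume {\rm(H1)}, and let $K$ be nonincreasing on $[0,\infty)$. Denote by $\triangle_D$ the Dirichlet Laplacian on $D:=(-1,1)^d$. Then, with the same constant $\sigma$, for all $J\in C_c^\infty(D)$,
\[L^{-\frac d2-2}\sum_{x\in Q_L}J(\tfrac xL)\,\phi^{Q_L}_x\ \xrightarrow{\ \rm law\ }\ \Nc\Big(0,\,\sigma^2\|(-\triangle_D)^{-1}J\|_{L^2(D)}^2\Big).\]
\end{theor}

Some cases are left open. We do not prove Theorem~\ref{th:box} for random-bond disorder, where in boxes we only get the upper bound of the predicted order $L^{\frac{4-d}2}$ on macroscopic averages (Proposition~\ref{prop:force}(i)). Our arguments do not cover covariances violating (H2), rough potentials as in~\cite{DEP}, or higher codimension, and they give no rate of convergence.

\subsection*{Outline of the article}
The proofs combine three ingredients.
\begin{enumerate}[$\bullet$]
\item \emph{Symmetry and monotonicity} (Section~\ref{sec:sym}). The ground state increases with the external force, and its mean response is exactly the Green function. These are classical facts~\cite{Topkis,SVBO}, and the second one is also the basis of~\cite{DEHP}.
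\item \emph{Representation formulas} (Section~\ref{sec:rep}). A Gaussian integration by parts expresses correlations of forces as sums over avalanches. A second one, performed on the set of environments where an avalanche occurs, produces a sum over triples of ground states with the weight $T\ge0$. The outcome is a covariance inequality in the spirit of Newman's~\cite{Newman}, with an error term that measures the size of avalanches. Integration by parts has been combined with shift invariance for directed polymers, e.g.\ in~\cite{GK}. Relations between force correlations and shock statistics are central in the physics literature~\cite{LeD,LW}.
\item \emph{Absence of macroscopic avalanches} (Sections~\ref{sec:crit}--\ref{sec:box}). The error term only involves uniform vertical shifts of the environment. In infinite volume, the response to such shifts has a law that does not depend on the scale of observation. Together with a concavity property, this makes the error negligible.
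\end{enumerate}
Items~(i) and~(ii) of Theorem~\ref{th:main} are proved in Section~\ref{sec:inf}, item~(iii) in Section~\ref{sec:whole}, and Theorem~\ref{th:box} in Section~\ref{sec:box}.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item Constants $C,c>0$ may depend on $d$, on $K$, and on fixed test functions. Other dependencies are shown by subscripts. We write $\lesssim$ for $\le C\times$.
\item For functions on the lattice, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the $\ell^2$ product and norm, and inequalities are pointwise. We write $a<b$ if $a\le b$ and $a\ne b$. A real number is identified with a constant function. For random variables, $\|\cdot\|_p$ is the $L^p$ norm.
\item $A_\Lambda$ is the operator $A$ on $\R^\Lambda$ with zero values outside $\Lambda$, and $G_\Lambda:=A_\Lambda^{-1}$. The Green function on $\Z^d$ is $G$. Recall that $0\le G_\Lambda(x,y)\le G(x-y)$, that $G(x)$ is comparable to $(1+|x|)^{2-d}$, and that $(G*G)(x)\sim c_d|x|^{4-d}$. In particular $G\in\ell^2$.
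\item $\Av_x$ denotes the average over $x\in Q_L$.
\end{enumerate}

\section{Symmetry and monotonicity}\label{sec:sym}

We first record some consequences of the assumptions. The function $h$ is odd, and for $u\ge0$ we have $h(u)\ge h(nu)/n\to0$ as $n\uparrow\infty$. Hence $\chi(u):=K(0)u-h(u)$ is superadditive on $[0,\infty)$, and
\begin{equation}\label{eq:chi}
0\le h(u)\le K(0)u,\qquad0\le\chi(u)\le\min\{K(0)u,Cu^2\}\qquad\text{for $u\ge0$}.
\end{equation}
By (H1), $F_x$ has continuous paths and $\sup_{[0,1]}|F_x|$ has all moments. By stationarity, so does $M_x:=\sup_u(1+|u|)^{-1/2}|F_x(u)|$. Since $K$ vanishes at infinity, its spectral measure has no atoms. The Fourier transform of a nonzero compactly supported signed measure has isolated zeros, so the integral of $F_x$ against such a measure has positive variance. In particular, the increments of $\eta_x$ over consecutive intervals form a nondegenerate Gaussian vector, and the law of $F_x$ has full support in $C([-2,2])$.

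In this section and the next, $\Lambda$ is a fixed finite set, and we drop the superscript $\Lambda$. For $w\in\R^\Lambda$, define
\[H^w(a):=\tfrac12\langle a-w,A_\Lambda(a-w)\rangle+\sum_{x\in\Lambda}\eta_x(a_x),\qquad V^w:=\min_{a\in\R^\Lambda}H^w(a).\]
Up to a constant, $H^w$ is the energy under the external force $A_\Lambda w$. Let $\phi^w$ be a minimizer, and set
\[f^w:=A_\Lambda(\phi^w-w)=(F_x(\phi_x^w))_{x\in\Lambda}.\]
We omit $w$ when $w=0$. Nonnegative forces correspond to the convex cone
\[\Cc:=\{w\in\R^\Lambda:A_\Lambda w\ge0\}\subset[0,\infty)^\Lambda,\]
which contains the nonnegative constants and $G_\Lambda q$ for all $q\ge0$. The vertical shift $(\theta_vF)_x:=F_x(\cdot+v_x)$ preserves the law of $F$. For a Lipschitz function $\omega$, we write
\[\bar\omega_x(w):=\E[\omega(\phi_x^w-\phi_x)].\]

\begin{lem}[Basic properties]\label{lem:basic}\mbox{}
\begin{enumerate}[(i)]
\item For each $w$ the minimizer is almost surely unique, and $w\mapsto\phi^w$ is continuous in every $L^p$, $p<\infty$.
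\item We have $\phi^{v+w}=v+\phi^w\circ\theta_v$, and $(-\phi^{-w})_w$ has the same law as $(\phi^w)_w$. In particular $\E[\phi^w]=w$.
\item If $w'-w\in\Cc$, then $\phi^w\le\phi^{w'}$ almost surely.
\item Let $\omega$ be concave, nondecreasing, and Lipschitz on $[0,\infty)$, with $\omega(0)=0$. For $v,v',w\in\Cc$,
\begin{equation}\label{eq:conc}
\bar\omega_x(w+v+v')-\bar\omega_x(w+v)-\bar\omega_x(w+v')+\bar\omega_x(w)\le0.
\end{equation}
Moreover, for $w\in\Cc$ and $0<s\le s_0$,
\begin{equation}\label{eq:defect}
\frac{\bar\omega_x(w)+\bar\omega_x(s)-\bar\omega_x(w+s)}s\le\frac{\bar\omega_x(s)}s-\frac{\bar\omega_x(s_0)}{s_0}+\operatorname{Lip}(\omega)\frac{w_x}{s_0}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
With $M:=\max_{x\in\Lambda}M_x$, we have
\begin{equation}\label{eq:apriori}
H^w(a)\le H^w(0)\quad\Longrightarrow\quad|a|\le C_\Lambda(1+|w|+M^2).
\end{equation}
Thus minimizers exist. Substituting $a\mapsto a+v$ gives the covariance of the set of minimizers under $\theta_v$, and the symmetry $F_x(u)\mapsto-F_x(-u)$ gives the reflection property. The function $V^w-\frac12\langle w,A_\Lambda w\rangle$ is concave in $w$, and the minimizer is unique wherever it is differentiable. By Fubini's theorem, almost sure uniqueness holds for almost every $w$, and by shift covariance it holds for every $w$. Continuity follows from uniqueness and~\eqref{eq:apriori}. This proves~(i) and~(ii).

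The energy is submodular,
\begin{equation}\label{eq:submod}
H^w(a\wedge b)+H^w(a\vee b)\le H^w(a)+H^w(b).
\end{equation}
If $w'-w\in\Cc$, then $H^{w'}-H^w$ is nonincreasing, so that $H^w(a\wedge b)+H^{w'}(a\vee b)\le H^w(a)+H^{w'}(b)$. Uniqueness then gives~(iii).

For~(iv), the variables $\alpha:=\phi_x-\phi_x^{-v}$, $\psi:=\phi_x^w-\phi_x$, and $\beta:=\phi_x^{w+v'}-\phi_x^w$ are nonnegative. By~(ii), the left-hand side of~\eqref{eq:conc} equals
\[\E\big[\omega(\alpha+\psi+\beta)-\omega(\alpha+\psi)-\omega(\psi+\beta)+\omega(\psi)\big]\le0.\]
In particular the continuous function $s\mapsto\bar\omega_x(w+s)$ is concave on $[0,\infty)$, whence
\[\frac{\bar\omega_x(w+s)-\bar\omega_x(w)}s\ge\frac{\bar\omega_x(w+s_0)-\bar\omega_x(w)}{s_0}\ge\frac{\bar\omega_x(s_0)-\operatorname{Lip}(\omega)w_x}{s_0}.\qedhere\]
\end{proof}

\section{Representation formulas}\label{sec:rep}

Our first formula relates the correlation of the forces in two ground states to their distance at a single site.

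\begin{prop}[Two-replica formula]\label{prop:two}
The function $\bar h_x$ is of class $C^1$ on $\R^\Lambda$, and
\begin{equation}\label{eq:two}
\frac{\partial\bar h_x}{\partial w_y}(w)=\E[f_xf_y^w]=\frac{\partial\bar h_y}{\partial w_x}(w).
\end{equation}
Moreover, for all $u,u'\in\R$,
\begin{equation}\label{eq:chaos}
\E\big[f_x\,(\eta_y(u)-\eta_y(u'))\big]=-\one_{x=y}\,\E\big[h(u-\phi_x)-h(u'-\phi_x)\big].
\end{equation}
\end{prop}

The next result is the core of the article. It is stated in terms of the symmetric matrix
\[m_\Lambda(x,y):=K(0)\one_{x=y}-\E[f_xf_y].\]

\begin{prop}[Correlations of the pinning force]\label{prop:force}
Let $x\in\Lambda$, $\gamma\in\R^\Lambda$, and $Y:=\langle\gamma,f\rangle$.
\begin{enumerate}[(i)]
\item If $\gamma\in\Cc$, then $0\le\E[f_xY]\le K(0)\gamma_x$, and $\E[Y^{2j}]\le(2j-1)!!\,(K(0)|\gamma|^2)^j$ for all integers $j\ge1$.
\item We have $m_\Lambda(x,y)\ge0$ and $\sum_ym_\Lambda(x,y)\le K(0)$. Hence $\E[Y^2]\le2K(0)|\gamma|^2$ for all $\gamma$.
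\item If $\gamma_x=0$, then for all $\Psi\in C^2_b(\R)$ and $s>0$, with $\psi^s:=\phi^s-\phi$,
\[\big|\E[f_x\Psi(Y)]\big|\le\|\Psi'\|_\infty\sum_y|\gamma_y|\,m_\Lambda(x,y)+\|\Psi''\|_\infty\frac{K(0)\|\gamma\|_\infty}s\sum_y|(A_\Lambda\gamma)_y|\,\E[\psi^s_x\psi^s_y].\]
\item We have $K(0)G_\Lambda(x,x)-\E[f_x\phi_x]\ge c$, with $c>0$ independent of $\Lambda$ and $x$.
\end{enumerate}
\end{prop}

Since $\phi_y=\langle G_\Lambda(y,\cdot),f\rangle$, item~(i) gives
\begin{equation}\label{eq:bounds}
0\le\E[f_x\phi_y]\le K(0)G(x-y),\quad0\le\E[\phi_x\phi_y]\le K(0)(G*G)(x-y),\quad\|\phi_x\|_p\le C_p.
\end{equation}
As $(u'-u)^2\le2(u'|u'|-u|u|)$ for $u'\ge u$, and as $\phi_x^s$ has the law of $\phi_x+s$, we also get
\begin{equation}\label{eq:psi2}
\E[(\psi_x^s)^2]\lesssim s\qquad\text{for $0\le s\le1$}.
\end{equation}

To prove these propositions we discretize the heights. Let $I_n:=\frac1n\Z\cap[-n,n]$, and let $\phi^{n,w}$ and $V^{n,w}$ be the minimizer and the minimum of $H^w$ on $I_n^\Lambda$. By~\eqref{eq:apriori}, discrete minimizers are bounded, and their limit points as $n\uparrow\infty$ and $w_n\to w$ minimize $H^w$ on $\R^\Lambda$. Therefore $\phi^{n,w}\to\phi^w$ and $V^{n,w}\to V^w$, and for any compact $W\subset\R^\Lambda$,
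\begin{equation}\label{eq:en}
e_n:=\sup\big\{|F_y(a_y)-(A_\Lambda(a-w))_y|:\ y\in\Lambda,\ w\in W,\ \text{$a$ minimizes $H^w$ on $I_n^\Lambda$}\big\}\to0.
\end{equation}
These convergences hold almost surely and in every $L^p$, $p<\infty$.

For $a\ne c$ in $I_n^\Lambda$, the difference $H^w(c)-H^w(a)$ is a nondegenerate Gaussian variable. For a function $Z(a,c)$, possibly random, we define the \emph{avalanche sum}
\[\rho_w[Z]:=\sum_{a<c}\E\Big[Z(a,c)\,\one_{\{a,c\text{ minimize }H^w\text{ on }I_n^\Lambda\}}\,\delta\big(H^w(c)-H^w(a)\big)\Big].\]
Here $\E[\,\cdot\,\delta(U)]$ means the conditional expectation given $U=0$, multiplied by the density of $U$ at $0$. Inside $\rho_w$ we write $S:=c-a$. For functions $\Theta(a)$ and $\Xi(a,c)$, set
\[\jump\Theta(a,c):=\Theta(c)-\Theta(a),\qquad\jump\Xi(a,b,c):=\Xi(a,c)-\Xi(a,b)-\Xi(b,c).\]
We call $\Xi$ \emph{superadditive} if $\jump\Xi(a,b,c)\ge0$ whenever $a<b<c$.

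\begin{lem}[Avalanche identities]\label{lem:wall}
Fix $n$ and $w$.
\begin{enumerate}[(i)]
\item For $v\in\Cc$, the map $\tau\mapsto\phi^{n,w+\tau v}$ is almost surely a nondecreasing step function. If it jumps from $a_i$ to $c_i$ at the times $\tau_i$, then, whenever $Z_\tau$ is nonnegative or bounded,
\[\E\Big[\sum_{i:\,0\le\tau_i\le s}Z_{\tau_i}(a_i,c_i)\Big]=\int_0^s\rho_{w+\tau v}\big[\langle A_\Lambda v,S\rangle Z_\tau\big]\,d\tau.\]
\item For deterministic $\Theta$,
\[\E\big[F_x(\phi_x^{n,w})\,\Theta(\phi^{n,w})\big]=\rho_w\big[h(S_x)\jump\Theta\big].\]
\item There are weights $\pi_w(a,b,c)\ge0$ such that, for deterministic $\Xi$ and all $y\in\Lambda$,
\[\rho_w\big[(F_y(c_y)-F_y(a_y))\,\Xi\big]=\sum_{a<b<c}\pi_w(a,b,c)\,T(b_y-a_y,c_y-b_y)\,\jump\Xi(a,b,c).\]
\end{enumerate}
\end{lem}

By~\eqref{eq:en}, the force difference in~(iii) is close to $(A_\Lambda S)_y$. In the limit, (iii) thus says that $y\mapsto\rho_w[S_y\Xi]$ is superharmonic for superadditive $\Xi$. The precise statement is~\eqref{eq:super} below.

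\subsection{Proof of Lemma~\ref{lem:wall}}
We describe the possible ties between minimizers, and then integrate by parts twice.

\step1 Structure of ties and proof of~(i).\\
Let $\xi$ be the nondegenerate Gaussian vector formed by the increments of the $\eta_x$, $x\in\Lambda$, between consecutive points of $I_n$. Set $\iota(a):=(\one_{a_x\ge u})_{x\in\Lambda,\,u\in I_n\setminus\{-n\}}$. Then $H^w(a)$ equals $\xi\cdot(\iota(a)-\iota(0))$ plus a deterministic term. The values of $\xi$ for which the set of minimizers is a given set $\mathcal M$, if there are any, form a relatively open polyhedron. Its codimension is the affine dimension of $\iota(\mathcal M)$.

By~\eqref{eq:submod}, $\mathcal M$ is stable under $\wedge$ and $\vee$, so it has a least element $a$ and a greatest element $c$. The map $\iota$ sends chains to affinely independent sets. In codimension one, we thus have $\mathcal M=\{a,c\}$ with $a<c$. In codimension two, $\mathcal M$ contains no chain of four elements. Two distinct elements $b,b'$ of $\mathcal M\setminus\{a,c\}$ must then satisfy $b\wedge b'=a$ and $b\vee b'=c$, hence $b'=a+c-b$. This leaves two possibilities:
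\begin{enumerate}[$\bullet$]
\item a \emph{triangle} $\mathcal M=\{a,b,c\}$ with $a<b<c$;
\item a \emph{square} $\mathcal M=\{a,b,b',c\}$, whose elements take at most two values at each site.
\end{enumerate}

Changing $w$ amounts to translating $\xi$. Almost surely, the line $w+\tau v$ therefore meets only ties of codimension one. For $a<c$, the difference $H^{w+\tau v}(c)-H^{w+\tau v}(a)$ is affine in $\tau$ with slope $-\langle A_\Lambda v,S\rangle\le0$. If the slope vanishes, this pair almost surely never ties. Otherwise it ties at a single time, after which $c$ is preferred. Conditioning on the value of this time gives~(i).

\step2 Proof of~(ii).\\
Let $\xi$ be a nondegenerate Gaussian vector in an affine space, and let $P$ be a polyhedron with nonempty interior in that space. Describe its facets by affine functions $\ell_i$ that are nonnegative on $P$. If $U$ is centered and jointly Gaussian with $\xi$, and if $B$ is Lipschitz, the Gaussian divergence theorem reads
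\begin{equation}\label{eq:div}
\E[UB\one_P]=\E\big[\Cov(U,\xi)\cdot\nabla B\,\one_P\big]+\sum_i\Cov(U,\ell_i)\,\E[B\one_P\,\delta(\ell_i)].
\end{equation}
The relevant covariances are
\begin{equation}\label{eq:cov}
\Cov\big(F_x(t),\eta_y(u)-\eta_y(u')\big)=-\one_{x=y}\big(h(u-t)-h(u'-t)\big).
\end{equation}
Apply~\eqref{eq:div} with $B=1$ and $U=F_x(a_x)$ to the polyhedron $P_a$ on which $a$ is a minimizer. The facet where $a$ ties with $c$ is described by $H^w(c)-H^w(a)$ and comes with the factor $-h(c_x-a_x)$. Multiply by $\Theta(a)$ and sum over $a$. Each facet appears twice, with opposite factors since $h$ is odd, and~(ii) follows.

\step3 Proof of~(iii).\\
Let $a<c$ be such that the wall $P_a\cap P_c$ has codimension one; other pairs do not contribute to $\rho_w$. Put $U:=F_y(c_y)-F_y(a_y)$. By~\eqref{eq:cov}, for any configuration $e$,
\begin{equation}\label{eq:three}
\Cov\big(U,H^w(e)-H^w(a)\big)=h(e_y-a_y)+h(c_y-e_y)+h(a_y-c_y).
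\end{equation}
The right-hand side is totally antisymmetric in $(a_y,e_y,c_y)$. Taking $e=c$ shows that $U$ is independent of $H^w(c)-H^w(a)$. After conditioning on $H^w(c)=H^w(a)$, the variable $U$ is therefore still centered and has the same covariances.

We apply~\eqref{eq:div} to the wall, inside its hyperplane. Its facets are ties of codimension two. Squares do not contribute, because~\eqref{eq:three} vanishes when two of the three values coincide. A triangle $a<b<c$ is a facet of exactly three walls, namely those of $(a,c)$, $(a,b)$, and $(b,c)$. By antisymmetry, the corresponding covariances are $T$, $-T$, and $-T$, with $T=T(b_y-a_y,c_y-b_y)$. All three come with the same weight
\[\pi_w(a,b,c):=\E\Big[\one_{\{\mathcal M=\{a,b,c\}\}}\,\delta\big(H^w(b)-H^w(a)\big)\,\delta\big(H^w(c)-H^w(b)\big)\Big],\]
since the pairs of energy differences involved are related by linear maps of determinant $\pm1$. Multiplying by $\Xi$ and summing over walls gives~(iii).\qed

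\subsection{Proof of Proposition~\ref{prop:two}}
Apply~\eqref{eq:div} to the polyhedra $P_a$ associated with $H^0$, with $U=F_x(a_x)$ and $B=V^{n,w}-V^{n,w'}$, and sum over $a$. The boundary terms cancel in pairs, as $B$ is continuous and $h$ is odd. By~\eqref{eq:cov}, what remains is
\[\E\big[F_x(\phi_x^{n,0})(V^{n,w}-V^{n,w'})\big]=-\E\big[h(\phi_x^{n,w}-\phi_x^{n,0})-h(\phi_x^{n,w'}-\phi_x^{n,0})\big].\]
Letting $n\uparrow\infty$, we find $\E[f_x(V^w-V^{w'})]=\bar h_x(w')-\bar h_x(w)$. On the other hand, by the envelope theorem,
\[V^w-V^{w'}=-\int_0^1\big\langle w-w',f^{w'+\tau(w-w')}\big\rangle\,d\tau.\]
With Lemma~\ref{lem:basic}(i), this proves the $C^1$ regularity and the first identity in~\eqref{eq:two}. The second follows from $\E[f_xf_y^w]=\E[f_x^{-w}f_y]=\E[f_x^wf_y]$, by Lemma~\ref{lem:basic}(ii). The same computation with $B=\eta_y(u)-\eta_y(u')$ gives~\eqref{eq:chaos} for rational $u,u'$, and then for all $u,u'$ by continuity.\qed

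\subsection{Proof of Proposition~\ref{prop:force}}
Let $\nu$ be a smooth, compactly supported probability density on $\R^\Lambda$, and set $\bar\rho_n[\cdot]:=\int\rho_w[\cdot]\,\nu(w)\,dw$. The integrands may depend on $w$. All limits below are taken as $n\uparrow\infty$, with $\Lambda$ and $\nu$ fixed.

\step1 A Stein-type identity and proof of~(i).\\
Let $\Psi\in C^1(\R)$ have a derivative of polynomial growth. Put $Y^w(a):=\langle\gamma,A_\Lambda(a-w)\rangle$ and $\Theta^w:=\Psi\circ Y^w$. The law of $f^w$ does not depend on $w$, so Lemma~\ref{lem:wall}(ii) gives
\begin{equation}\label{eq:st1}
\lim\bar\rho_n\big[h(S_x)\jump{\Theta^w}\big]=\E[f_x\Psi(Y)].
\end{equation}
By Lemma~\ref{lem:wall}(i), the weak derivative of $w\mapsto\E[\Theta^w(\phi^{n,w})]$ in the direction $v:=G_\Lambda(\cdot,x)$ is
\[\rho_w\big[S_x\jump{\Theta^w}\big]-\gamma_x\E\big[\Psi'(Y^w(\phi^{n,w}))\big].\]
The function $w\mapsto\E[\Theta^w(\phi^{n,w})]$ converges, locally boundedly, to the constant $\E[\Psi(Y)]$. Testing its derivative with $\nu$, we obtain
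\begin{equation}\label{eq:st2}
\lim\bar\rho_n\big[S_x\jump{\Theta^w}\big]=\gamma_x\E[\Psi'(Y)].
\end{equation}
Hence, whatever the choice of $\nu$,
\begin{equation}\label{eq:st3}
K(0)\gamma_x\E[\Psi'(Y)]-\E[f_x\Psi(Y)]=\lim\bar\rho_n\big[\chi(S_x)\jump{\Theta^w}\big].
\end{equation}
If $\gamma\in\Cc$ and $\Psi$ is nondecreasing, then $\jump{\Theta^w}\ge0$. By~\eqref{eq:chi}, \eqref{eq:st1}, and~\eqref{eq:st3}, we get
\[0\le\E[f_x\Psi(Y)]\le K(0)\gamma_x\E[\Psi'(Y)].\]
The choice $\Psi(z)=z$ gives the first part of~(i). For the second, take $\Psi(z)=z^{2j-1}$, multiply by $\gamma_x\ge0$, sum over $x$, and iterate.

\step2 Superharmonicity and proof of~(ii).\\
Write $\mu_y[\Xi]:=\bar\rho_n[(A_\Lambda S)_y\,\Xi]$. Let $\Xi$ be deterministic and superadditive, with $|\Xi|\le C_0S_x^2(1+|S|)$ for some $C_0$ independent of $n$ and $w$. We claim that
\begin{equation}\label{eq:super}
\liminf\mu_y[\Xi]\ge0\qquad\text{for all $y\in\Lambda$}.
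\end{equation}
By Lemma~\ref{lem:wall}(iii) and (H2), it is enough to check that $\bar\rho_n[S_xZ]\to0$, where
\[Z:=\big|(A_\Lambda S)_y-F_y(c_y)+F_y(a_y)\big|\,S_x(1+|S|).\]
Enclose the support of $\nu$ in a compact cylinder $W$ with axis $G_\Lambda(\cdot,x)$, and apply Lemma~\ref{lem:wall}(i) on each segment parallel to the axis. At each jump the first factor of $Z$ is at most $2e_n$. By monotonicity, the jumps $S_x$ add up to the total displacement at $x$. With~\eqref{eq:apriori} and~\eqref{eq:en}, we conclude that
\[\bar\rho_n[S_xZ]\le C_{\Lambda,\nu}\,\E\big[e_n(1+M^4)\big]\to0.\]

Now take $\Xi_1:=\chi(S_x)$, which is admissible by~\eqref{eq:chi}. Identity~\eqref{eq:st3} with $\Psi(z)=z$ and $\gamma=\one_{\{y\}}$ reads
\begin{equation}\label{eq:m}
m_\Lambda(x,y)=\lim\mu_y[\Xi_1],
\end{equation}
so that $m_\Lambda\ge0$. Item~(i) with $\gamma=1$ gives $\sum_ym_\Lambda(x,y)\le K(0)$. The variance bound follows from Schur's test.

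\step3 Proof of~(iii).\\
Let $k_y:=|(A_\Lambda\gamma)_y|$ and define
\[\Psi'_{ac}:=\int_0^1\Psi'\big(Y^w(a+\tau S)\big)\,d\tau,\qquad\Xi:=\chi(S_x)\Psi'_{ac},\qquad\Xi_2:=\chi(S_x)\langle k,S\rangle.\]
Since $\jump{\Theta^w}=\Psi'_{ac}\langle\gamma,A_\Lambda S\rangle$ and $\gamma_x=0$, identity~\eqref{eq:st3} becomes
\[\E[f_x\Psi(Y)]=-\lim\sum_y\gamma_y\,\mu_y[\Xi].\]
For $a<b<c$, put $S':=b-a$ and $S'':=c-b$. Then
\[\jump\Xi=\jump{\Xi_1}\Psi'_{ac}+\chi(S'_x)(\Psi'_{ac}-\Psi'_{ab})+\chi(S''_x)(\Psi'_{ac}-\Psi'_{bc}).\]
The two differences are bounded by $\|\Psi''\|_\infty\langle k,S''\rangle$ and $\|\Psi''\|_\infty\langle k,S'\rangle$, respectively. The superadditivity of $\chi$ gives
\[\jump{\Xi_2}\ge\chi(S_x')\langle k,S''\rangle+\chi(S_x'')\langle k,S'\rangle\ge0.\]
Thus $\Xi_2$ and both functions $\|\Psi'\|_\infty\Xi_1+\|\Psi''\|_\infty\Xi_2\pm\Xi$ are superadditive. Applying~\eqref{eq:super} to all three, and using~\eqref{eq:m}, we find
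\begin{equation}\label{eq:pre}
\big|\E[f_x\Psi(Y)]\big|\le\|\Psi'\|_\infty\sum_y|\gamma_y|\,m_\Lambda(x,y)+\|\Psi''\|_\infty\|\gamma\|_\infty\limsup\sum_y\mu_y[\Xi_2].
\end{equation}

The last sum equals $\bar\rho_n[\langle A_\Lambda1,S\rangle\Xi_2]$, and so counts the avalanches caused by a constant shift. Choose for $\nu$ the density of $w_0+\tau$, where $w_0$ has a smooth compactly supported density $\nu_0$ and $\tau$ is independent and uniform on $[0,s]$. By Lemma~\ref{lem:wall}(i) with $v=1$ and the superadditivity of $\Xi_2$,
\[\sum_y\mu_y[\Xi_2]\le\frac1s\int\E\big[\Xi_2(\phi^{n,w},\phi^{n,w+s})\big]\,\nu_0(w)\,dw\ \longrightarrow\ \frac1s\,\E\big[\chi(\psi^s_x)\langle k,\psi^s\rangle\big].\]
Inserting this into~\eqref{eq:pre} and using $\chi(u)\le K(0)u$ proves~(iii).

\step4 Proof of~(iv).\\
By the full support property, the event
\[\mathcal E:=\big\{\eta_x(u+1)+\eta_x(u-1)-2\eta_x(u)<-2d\ \text{ for all }|u|\le1\big\}\]
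has positive probability. On $\mathcal E$, for $n\ge2$, no minimizer $a$ has $|a_x|\le1$, since one of the moves $a_x\mapsto a_x\pm1$ would lower the energy.

Let $v:=G_\Lambda(\cdot,x)$, so that $v_x\ge\frac1{2d}$. Choose for $\nu$ the density of $w_0+\tau v$, with $w_0$ as above, $|w_0|\le1$, and $\tau$ uniform on $[-N,N]$. By~\eqref{eq:bounds}, we can fix $N$ independently of $\Lambda$ and $x$ such that $\phi_x^{w_0-Nv}<0<\phi_x^{w_0+Nv}$ with probability at least $1-\frac12\mathbb P[\mathcal E]$. If $\mathcal E$ holds as well, then for large $n$ the path $\tau\mapsto\phi_x^{n,w_0+\tau v}$ has a jump of size at least $2$. By~\eqref{eq:st3} with $\gamma=v$ and $\Psi(z)=z$, and by Lemma~\ref{lem:wall}(i),
\[K(0)G_\Lambda(x,x)-\E[f_x\phi_x]=\lim\bar\rho_n[S_x\chi(S_x)]\ge\frac{\mathbb P[\mathcal E]\,\chi(2)}{4N}.\]
Finally $\chi(2)>0$, since a covariance that is constant near $0$ is constant.\qed

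\section{The infinite-volume ground state}\label{sec:inf}

\subsection{Proof of Theorem~\ref{th:main}(i)}
Uniqueness comes from a stationary version of the classical non-crossing argument for minimizers, cf.~\cite{Moser}.

\step1 Uniqueness.\\
Let $\phi,\phi'$ be centered stationary ground states, taken conditionally independent given $F$. Then $(F,\phi,\phi')$ is stationary. Let $\Gamma_z\ge0$ be the energy gained by optimizing $\phi\wedge\phi'$ at the single site $z$.

As a competitor for $\phi$ in $Q_N$, take $\phi\wedge\phi'$, optimized at all even sites of $Q_{N-1}$. As a competitor for $\phi'$ in $Q_N$, take $\phi\vee\phi'$. Adding the two minimality conditions and using submodularity, we get
\[\sum_{z\in Q_{N-1},\ z\text{ even}}\Gamma_z\lesssim\sum_{x\in Q_{N+1}\setminus Q_{N-1}}\big(|\phi_x|^2+|\phi'_x|^2\big).\]
Taking expectations and letting $N\uparrow\infty$ gives $\Gamma_z=0$ almost surely. Hence $\phi\wedge\phi'$ solves~\eqref{eq:EL}.

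The nonnegative function $v:=\phi-\phi\wedge\phi'$ then satisfies $(Av)_z=0$ at each of its zeros $z$. It therefore vanishes everywhere or nowhere. On the invariant event that $v$ is positive everywhere, the ergodic theorem would give $\phi-\phi'$ a positive spatial average. This event is thus negligible, so $\phi\le\phi'$, and by symmetry $\phi=\phi'$. Applied to two conditionally independent copies of one field, this also shows that it is a measurable function of $F$, which is covariant by stationarity.

\step2 Existence and convergence.\\
Let $U$ be uniform in $Q_L$ and independent of $F$. By~\eqref{eq:bounds}, the laws of $(F_{U+\cdot},\phi^{Q_L}_{U+\cdot})$ are tight in $(C(\R)\times\R)^{\Z^d}$. Any limit point is a stationary ground state. It inherits the covariance bound in~\eqref{eq:bounds}, so it is centered. By Step~1, it is the law of $(F,\phi(F))$ for a unique field $\phi$.

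The pair $(F_{U+\cdot},\phi_U)$ has the law of $(F,\phi_0(F))$ for every $L$. In any limit point of the law of $(F_{U+\cdot},\phi_U,\phi_U^{Q_L})$, the last two components are thus the same function of the first. Hence $\phi_U^{Q_L}-\phi_U\to0$ in probability, and in $L^p$ by~\eqref{eq:bounds}.\qed

\medskip
We note three consequences. First, suitable translates of the boxes $Q_L$ form a sequence $\Lambda_j$, eventually containing every finite set, such that
\begin{equation}\label{eq:exh}
\phi_x^{\Lambda_j}\to\phi_x\quad\text{in $L^p$, for all $x\in\Z^d$ and $p<\infty$}.
\end{equation}
For $w:\Z^d\to\R$, we define $\phi^w:=w+\phi\circ\theta_w$, which is the limit of the corresponding finite-volume objects. We extend the notation $\bar\omega_x(w)$ accordingly. For constant $w=s$ this quantity does not depend on $x$, and we write $\bar\omega(s)$. Finite-volume quantities carry a superscript $\Lambda$ whenever both kinds occur.

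Second, bounded continuous functions of finitely many $F_x$ are dense in $L^2$, and $\theta_w$ preserves the measure. Therefore
\begin{equation}\label{eq:cont}
\|\phi_0\circ\theta_w-\phi_0\|_2\to0\qquad\text{as $w\to0$ pointwise}.
\end{equation}

Third, $G_{\Lambda_j}q\to G*q$ in $\ell^2$ for finitely supported $q$. By Proposition~\ref{prop:force}(ii), for finitely supported $q$ and $\gamma$,
\begin{equation}\label{eq:approx}
\E\big[(\langle q,\phi\rangle-\langle\gamma,f\rangle)^2\big]\le2K(0)\,|G*q-\gamma|^2.
\end{equation}

\subsection{Proof of Theorem~\ref{th:main}(ii)}
Set $m(x):=K(0)\one_{x=0}-\E[f_0f_x]$. By Proposition~\ref{prop:force}(ii) and~\eqref{eq:exh}, we have $m\ge0$ and $\sum_xm(x)\le K(0)$. Thus $\sigma^2=K(0)-\sum_xm(x)\ge0$ is well defined.

\step1 Decay of correlations.\\
By~\eqref{eq:bounds}, both $\E[f_0\phi_x]$ and $\E[\phi_0\phi_x]$ vanish at infinity. Applying $A$ and the maximum principle, we identify them as
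\begin{equation}\label{eq:ident}
\E[f_0\phi_\cdot]=K(0)G-G*m,\qquad\E[\phi_0\phi_\cdot]=K(0)\,G*G-G*G*m.
\end{equation}
In particular $G*m\le K(0)G$, again by~\eqref{eq:bounds}. Fix $\e>0$ and split the sum defining $(G*G*m)(x)$. By dominated convergence,
\[|x|^{d-4}\sum_{|y-x|>\e|x|}(G*G)(x-y)\,m(y)\to c_d\sum_ym(y).\]
For the other terms, $(G*G)(z)\lesssim(1+|z|)^2G(z)$ gives, for large $|x|$,
\[\sum_{|y-x|\le\e|x|}(G*G)(x-y)\,m(y)\lesssim\e^2|x|^2(G*m)(x)\lesssim\e^2|x|^{4-d}.\]
Letting $\e\downarrow0$ proves the stated asymptotics.

\step2 Proof that $0<\sigma^2<K(0)$.\\
Proposition~\ref{prop:force}(iv) and~\eqref{eq:ident} give $(G*m)(0)>0$, hence $\sigma^2<K(0)$. For the lower bound we project on single-site variables, as in~\cite{AW}. We have $|Q_L|^{-1}\Var(\sum_{x\in Q_L}f_x)\to\sigma^2$. Testing with $\sum_{x\in Q_L}(\eta_x(u)-\eta_x(u'))$ and using~\eqref{eq:chaos}, we obtain
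\[\big(\E[h(u-\phi_0)]-\E[h(u'-\phi_0)]\big)^2\le\sigma^2\Var\big(\eta_0(u)-\eta_0(u')\big).\]
Let $\mathcal H(u):=\int_0^uh$, which is even, nondecreasing on $[0,\infty)$, and not identically zero. If $\sigma=0$, the function $u\mapsto\E[\mathcal H(u-\phi_0)]$ is affine and nonnegative, hence constant. Letting $u\uparrow\infty$ shows that this constant is $\sup\mathcal H>0$. This is impossible for $u$ in the support of the law of $\phi_0$, since $\mathcal H(0)=0$.\qed

\section{A criterion for asymptotic normality}\label{sec:crit}

Both scaling limits follow from the next statement. For each $L$, let $\Lambda=\Lambda(L)$ be a finite set containing $Q_L$, and put
\[\ell:=L^{2-\frac d2},\qquad q:=L^{-2}\one_{Q_L},\qquad g:=G_\Lambda q.\]
The scale $\ell$ is the expected size of a macroscopic average of the interface. The bound on the Green function gives
\begin{equation}\label{eq:g}
0\le g_x\lesssim(1+|x|/L)^{2-d},\qquad|g|^2\lesssim L^d,\qquad\langle q,g\rangle\lesssim L^{d-2}.
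\end{equation}

\begin{prop}[White noise limit of the force]\label{prop:crit}
Assume that, as $L\uparrow\infty$,
\begin{enumerate}[(a)]
\item $\Av_x\E[|\phi_x^\Lambda-\phi_x|^2]\to0$;
\item $\lim_{r\uparrow\infty}\limsup_{L\uparrow\infty}\Av_x\sum_{y\in Q_L,\,|y-x|>r}m_\Lambda(x,y)=0$;
\item for all fixed $\e,\e'>0$, with $s:=\e\ell$ and $t:=\e'\ell$,
\[\sum_{x\in\Lambda}g_xT_x=o(\ell L^d),\qquad\text{where}\quad T_x:=\bar h^\Lambda_x(tg)+\bar h^\Lambda_x(s)-\bar h^\Lambda_x(tg+s).\]
\end{enumerate}
Then, for all $\zeta\in C_c^\infty(D)$, the variable $W:=L^{-d/2}\sum_x\zeta(\frac xL)f^\Lambda_x$ converges in law to $\Nc(0,\sigma^2\|\zeta\|_{L^2}^2)$.
\end{prop}

By Lemma~\ref{lem:basic}(ii),
\begin{equation}\label{eq:Tx}
T_x=\E[T(\alpha_x,\beta_x)]\ge0,\qquad\alpha:=\phi^{\Lambda,tg}-\phi^\Lambda,\quad\beta:=\phi^{\Lambda,tg+s}-\phi^{\Lambda,tg}.
\end{equation}
Since $T$ vanishes when one of its arguments does, condition~(c) says that a localized force and a uniform shift rarely move the same site.

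\begin{proof}
In this proof all ground states and forces are those of $\Lambda$.

\step1 Response to a uniform shift: for $s=\e\ell$,
\begin{equation}\label{eq:nogiant}
\limsup_{L\uparrow\infty}L^{-d}\,\E[\langle q,\psi^s\rangle^2]\lesssim\e^2.
\end{equation}
Let $X^w:=\langle g,f^w\rangle=\langle q,\phi^w-w\rangle$ and $p(w):=\E[X^0X^w]$. Since $\langle q,\psi^s\rangle=s\langle q,1\rangle+X^s-X^0$,
\[\E[\langle q,\psi^s\rangle^2]=s^2\langle q,1\rangle^2+2(p(0)-p(s)).\]
The first term is $\lesssim\e^2L^d$, and we show that $p(0)-p(s)=o(L^d)$.

For $0\le\tau\le t=\e'\ell$, the variable $\langle q,\phi^{\tau g}-\phi\rangle$ is nonnegative with mean $\tau\langle q,g\rangle$. Hence
\[\|X^{\tau g}-X^0\|_1\le2\tau\langle q,g\rangle\lesssim\e'L^{d/2}.\]
Also $\|X^w\|_4\lesssim L^{d/2}$ by Proposition~\ref{prop:force}(i). Interpolation gives $\|X^{\tau g}-X^0\|_2\lesssim(\e')^{1/3}L^{d/2}$. By shift covariance, it follows that $|p(w+\tau g)-p(w)|\lesssim(\e')^{1/3}L^d$ for every $w$. Averaging over $\tau$ and using~\eqref{eq:two},
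\begin{align*}
0\le p(0)-p(s)&\le C(\e')^{1/3}L^d+\frac1t\int_0^t\big(p(\tau g)-p(s+\tau g)\big)\,d\tau\\
&=C(\e')^{1/3}L^d+\frac1t\sum_xg_xT_x.
\end{align*}
The last term is $o(L^d)$ by~(c). As $\e'$ is arbitrary, \eqref{eq:nogiant} follows.

\step2 Conclusion.\\
We use Stein's method in the form of~\cite{Bolthausen}. Let $\gamma_x:=L^{-d/2}\zeta(\frac xL)$, and fix $r\ge1$ and $\Psi\in C_b^2(\R)$. For $x$ in the support of $\gamma$, set
\[\gamma^x:=\gamma\,\one_{|\cdot-x|>r},\qquad Y_x:=\langle\gamma^x,f\rangle,\qquad N_x:=W-Y_x.\]
Then $\|N_x\|_4\le C_rL^{-d/2}$, and Taylor's formula gives
\begin{equation}\label{eq:stein}
\E[W\Psi(W)]=\E\Big[\Psi'(W)\sum_x\gamma_xf_xN_x\Big]+\sum_x\gamma_x\E[f_x\Psi(Y_x)]+O_r(L^{-d/2}).
\end{equation}
The infinite-volume force is a factor of an i.i.d.\ field, hence ergodic. By~(a) and the mean ergodic theorem,
\[\sum_x\gamma_xf_xN_x\to\sigma_r^2\|\zeta\|_{L^2}^2\quad\text{in $L^1$},\qquad\sigma_r^2:=K(0)-\sum_{|y|\le r}m(y).\]

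We bound the second sum in~\eqref{eq:stein} with Proposition~\ref{prop:force}(iii), taking $s=\e\ell$. For large $L$,
\[|(A_\Lambda\gamma^x)_y|\lesssim L^{-d/2}\big(q_y+\one_{|y-x|\le r+1}\big).\]
Using~\eqref{eq:psi2} for the sites near $x$, we find
\[\sum_x|\gamma_x|\,\big|\E[f_x\Psi(Y_x)]\big|\lesssim\Av_x\sum_{y\in Q_L,\,|y-x|>r}m_\Lambda(x,y)+\frac{L^{2-\frac{3d}2}}s\,\E[\langle q,\psi^s\rangle^2]+C_rL^{-\frac d2}.\]
Since $L^{2-3d/2}/s=\e^{-1}L^{-d}$, the middle term is asymptotically $\lesssim\e$ by~\eqref{eq:nogiant}. Letting $L\uparrow\infty$, then $\e\downarrow0$ and $r\uparrow\infty$, and using~(b), we conclude that
\[\E[W\Psi(W)]-\sigma^2\|\zeta\|_{L^2}^2\,\E[\Psi'(W)]\to0.\]
The variables $W$ are bounded in $L^2$ by Proposition~\ref{prop:force}(ii). Taking sines and cosines for $\Psi$, we see that the characteristic function of any limit point solves the differential equation of $\Nc(0,\sigma^2\|\zeta\|_{L^2}^2)$.
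\end{proof}

\section{Proof of the scaling limit in the whole space}\label{sec:whole}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
By~\eqref{eq:exh}, we can choose $\Lambda=\Lambda(L)\supset Q_{L^2}$ such that
\begin{equation}\label{eq:close}
\|\phi_x^\Lambda-\phi_x\|_2\le L^{-2d}\qquad\text{for all $x\in Q_{L^2}$}.
\end{equation}
Condition~(a) of Proposition~\ref{prop:crit} is then clear. So is~(b), because $m$ is summable and $m_\Lambda(x,y)=m(x-y)+O(L^{-2d})$ for $x,y\in Q_L$.

\step1 Verification of~(c).\\
We use~\eqref{eq:Tx}. As $T(\alpha,\beta)\le2K(0)\alpha$, we have $T_x\lesssim tg_x$. By~\eqref{eq:g}, for $N\ge1$,
\[\sum_{x\notin Q_{NL}}g_xT_x\lesssim tN^{4-d}L^d.\]
It thus suffices to show that $T_x=o(s)$ uniformly in $x\in Q_{L^2}$.

Let $\omega(u):=1-e^{-u}$. Since $K$ is bounded and Lipschitz, and since $\beta\le(1+\beta)\omega(\beta)$, we have for all $N'\ge1$,
\[T(\alpha,\beta)=\int_0^\beta\big(K(u)-K(\alpha+u)\big)\,du\lesssim\omega(\alpha)\beta\lesssim N'\omega(\alpha)\omega(\beta)+\frac{\beta^2}{N'}.\]
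Moreover $\omega(\alpha)\omega(\beta)=\omega(\alpha)+\omega(\beta)-\omega(\alpha+\beta)$. For fixed $s_0>0$ and large $L$, inequalities~\eqref{eq:defect} and~\eqref{eq:psi2} therefore yield
\[\frac{T_x}s\lesssim N'\Big(\frac{\bar\omega^\Lambda_x(s)}s-\frac{\bar\omega^\Lambda_x(s_0)}{s_0}+\frac{tg_x}{s_0}\Big)+\frac1{N'}.\]
By~\eqref{eq:close} and shift covariance, we may replace $\bar\omega^\Lambda_x$ by $\bar\omega$, with an error $O(L^{-2d})=o(s)$. The function $\bar\omega$ does not depend on $L$. It is concave with $0\le\bar\omega(s)\le s$, so it has a finite right derivative at $0$. Hence
\[\limsup_{L\uparrow\infty}\max_{x\in Q_{L^2}}\frac{T_x}s\lesssim N'\Big(\bar\omega'(0^+)-\frac{\bar\omega(s_0)}{s_0}\Big)+\frac1{N'}.\]
Letting $s_0\downarrow0$ and then $N'\uparrow\infty$ proves~(c).

\step2 From forces to heights.\\
Proposition~\ref{prop:crit} and~\eqref{eq:close} show that $L^{-d/2}\sum_x\zeta(\frac xL)f_x$ converges in law to $\Nc(0,\sigma^2\|\zeta\|_{L^2}^2)$ for $\zeta\in C_c^\infty(D)$. Replacing $L$ by a fixed multiple extends this to all $\zeta\in C_c^\infty(\R^d)$. By~\eqref{eq:approx} and the asymptotics of $G$,
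\[\limsup_{L\uparrow\infty}\Big\|L^{-\frac d2-2}\sum_xJ(\tfrac xL)\phi_x-L^{-\frac d2}\sum_x\zeta(\tfrac xL)f_x\Big\|_2\lesssim\|(-\triangle)^{-1}J-\zeta\|_{L^2(\R^d)}.\]
Since $d\ge5$, we have $(-\triangle)^{-1}J\in L^2(\R^d)$. The right-hand side can thus be made arbitrarily small, and the claim follows.
\end{proof}

\section{Proof of the scaling limit in boxes}\label{sec:box}

Assume now that $K$ is nonincreasing on $[0,\infty)$. Then $h$ is concave and nondecreasing there, so (H2) holds and Lemma~\ref{lem:basic}(iv) applies to $\omega=h$. For $\Lambda=Q_L$ we have no estimate like~\eqref{eq:close}. It is replaced by a second formula for the amplitude. By concavity, the limit
\[\sigma_*^2:=\lim_{s\downarrow0}\frac{\bar h(s)}s=\sup_{s>0}\frac1s\,\E[h(\phi_0^s-\phi_0)]\le K(0)\]
exists. We shall see that $\sigma_*=\sigma$, and the following is the harder inequality.

\begin{prop}\label{prop:amp}
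If $K$ is nonincreasing on $[0,\infty)$, then $\sigma^2\le\sigma_*^2$.
\end{prop}

\begin{proof}
Here we work on $\Z^d$. Let $g:=G*q$, where $q$ is the multiple of $\one_{Q_L}$ for which $\max g=1$. Then $g$ satisfies~\eqref{eq:g}, $|g|^2\ge cL^d$, and $|g_x-g_y|\lesssim|x-y|/L$. Since $\frac74(d-2)>d$, we have for all $\kappa\ge0$,
\begin{equation}\label{eq:min}
\sum_xg_x\min\{g_x,\kappa\}\le\kappa^{1/4}\sum_xg_x^{7/4}\lesssim\kappa^{1/4}L^d.
\end{equation}
For $s,t\ge0$, define
\[\Phi_x(s,t):=\bar h_x(s+tg),\qquad p(w):=\E\big[\langle q,\phi\rangle\langle q,\phi^w-w\rangle\big].\]

\step1 Two properties of $p$: for $s,t,s',t'\ge0$,
\begin{gather}
\int_t^{t'}p(s+\tau g)\,d\tau=\sum_xg_x\big(\Phi_x(s,t')-\Phi_x(s,t)\big),\label{eq:p1}\\
s+tg\le s'+t'g\quad\Longrightarrow\quad p(s+tg)\ge p(s'+t'g).\label{eq:p2}
\end{gather}
The functions $s+tg$ are nonnegative and superharmonic, so their restrictions to any finite $\Lambda$ belong to $\Cc$. By~\eqref{eq:two}, the vector field $(\bar h_x^\Lambda)_{x\in\Lambda}$ is the gradient of some $\mathcal R\in C^2(\R^\Lambda)$. The second derivative of $\mathcal R$ in the direction $g|_\Lambda$ is
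\[p_\Lambda(w):=\E\big[\langle g,f^\Lambda\rangle\langle g,f^{\Lambda,w}\rangle\big].\]
This gives~\eqref{eq:p1} in $\Lambda$. By~\eqref{eq:conc}, for $\e>0$ all partial derivatives of
\[w\mapsto\mathcal R(w+2\e g)-2\mathcal R(w+\e g)+\mathcal R(w)\]
are nonpositive on the convex set $\Cc$. Dividing by $\e^2$ and letting $\e\downarrow0$ gives~\eqref{eq:p2} in $\Lambda$.

We now take $\Lambda=\Lambda_j$ and let $j\uparrow\infty$. As $g\one_\Lambda-G_\Lambda q\to0$ in $\ell^2$, Proposition~\ref{prop:force}(ii) and~\eqref{eq:exh} give $p_\Lambda(w)\to p(w)$, boundedly. The sum in~\eqref{eq:p1} passes to the limit because its terms are bounded by $K(0)|t'-t|g_x^2$.

\step2 Equicontinuity: there is $\kappa(s_0)$, independent of $L$ and tending to $0$ as $s_0\downarrow0$, such that
\begin{equation}\label{eq:equi}
p(0)-p(s_0)\lesssim\kappa(s_0)^{1/4}L^d.
\end{equation}
For $r>0$ and $\tau\in[r,2r]$, we have $r+\tau g\le3r$ and $9r\le9r+\tau g$. Using~\eqref{eq:p2}, and then averaging over $\tau$ with~\eqref{eq:p1}, we get $p(3r)-p(9r)\le\sum_xg_xE_x(r)$, where
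\[E_x(r):=\frac1r\big(\Phi_x(r,2r)-\Phi_x(r,r)-\Phi_x(9r,2r)+\Phi_x(9r,r)\big).\]
By~\eqref{eq:conc}, the right derivatives $\partial_s\Phi_x$ and $\partial_t\Phi_x$ exist and are nonincreasing in both variables. They are nonnegative by monotonicity. Grouping the four terms in the two possible ways, we obtain
\[E_x(r)\le\partial_t\Phi_x(r,r)-\partial_t\Phi_x(9r,9r),\qquad E_x(r)\le8\big(\partial_s\Phi_x(r,r)-\partial_s\Phi_x(9r,9r)\big).\]
Sum over $r=3^{-j}s_0$, $j\ge2$. Both bounds telescope with multiplicity two, and $s\mapsto p(s)$ is continuous by~\eqref{eq:cont}. Hence
\[p(0)-p(s_0)\le16\sum_xg_x\min\big\{\partial_t\Phi_x(0,0),\ \partial_s\Phi_x(0,0)-\partial_s\Phi_x(s_0,s_0)\big\}.\]
Now $\partial_t\Phi_x(0,0)\le K(0)g_x$ and $\partial_s\Phi_x(0,0)=\sigma_*^2$. By concavity and monotonicity,
\[\partial_s\Phi_x(s_0,s_0)\ge\frac{\Phi_x(s_0+\sqrt{s_0},s_0)-\Phi_x(s_0,s_0)}{\sqrt{s_0}}\ge\frac{\bar h(\sqrt{s_0})-2K(0)s_0}{\sqrt{s_0}}=:\sigma_*^2-\kappa(s_0).\]
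Then $\kappa(s_0)\to0$, and~\eqref{eq:equi} follows from~\eqref{eq:min}.

\step3 Conclusion.\\
By~\eqref{eq:p1} and~\eqref{eq:p2},
\[p(s_0)\le\frac1{s_0}\int_0^{s_0}p(\tau g)\,d\tau=\frac1{s_0}\sum_xg_x\,\bar h_x(s_0g).\]
Since $g$ varies slowly, \eqref{eq:cont} and shift covariance imply that $\bar h_x(s_0g)-\bar h(s_0g_x)\to0$ uniformly in $x$ as $L\uparrow\infty$. This difference is also at most $K(0)s_0g_x$, and $\bar h(s_0g_x)\le\sigma_*^2s_0g_x$. With~\eqref{eq:min}, we get $p(s_0)\le\sigma_*^2|g|^2+o(L^d)$.

On the other hand, \eqref{eq:approx} gives $p(0)=K(0)|g|^2-\langle g,m*g\rangle\ge\sigma^2|g|^2$. Inserting both bounds into~\eqref{eq:equi} yields $\sigma^2-\sigma_*^2\lesssim\kappa(s_0)^{1/4}$. It remains to let $s_0\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:box}]
We check the conditions of Proposition~\ref{prop:crit} for $\Lambda=Q_L$. Condition~(a) is Theorem~\ref{th:main}(i). Let $b_x$ be the derivative of $s\mapsto\bar h_x^\Lambda(s)$ at $0$. By concavity and~\eqref{eq:two}, for all $s_0>0$ and $r\ge1$,
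\begin{equation}\label{eq:sandwich}
\frac{\bar h_x^\Lambda(s_0)}{s_0}\le b_x=K(0)-\sum_ym_\Lambda(x,y)\le K(0)-\sum_{|y-x|\le r}m_\Lambda(x,y).
\end{equation}
By Theorem~\ref{th:main}(i), the averages over $x$ of the two outer terms converge to $\bar h(s_0)/s_0$ and $\sigma_r^2$, respectively. Letting $s_0\downarrow0$ and $r\uparrow\infty$, and using Proposition~\ref{prop:amp}, we obtain
\[\sigma_*^2=\sigma^2=\lim_{L\uparrow\infty}\Av_xb_x.\]
The average in condition~(b) therefore converges to $\sigma_r^2-\sigma^2$ as $L\uparrow\infty$, which proves~(b).

For~(c), inequality~\eqref{eq:defect} with $\omega=h$, together with $\bar h_x^\Lambda(s)\le sb_x$, gives
\[0\le\frac{T_x}s\le b_x-\frac{\bar h_x^\Lambda(s_0)}{s_0}+K(0)\frac{tg_x}{s_0}.\]
The average of the right-hand side tends to $\sigma^2-\bar h(s_0)/s_0$, which vanishes as $s_0\downarrow0$. Since $g$ is bounded, (c) follows.

Thus $L^{-d/2}\sum_x\zeta(\frac xL)f^{Q_L}_x$ converges in law to $\Nc(0,\sigma^2\|\zeta\|_{L^2}^2)$ for all $\zeta\in C_c^\infty(D)$. By Proposition~\ref{prop:force}(ii) and the $L^2$ convergence of the discrete Dirichlet problem in a cube,
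\[\limsup_{L\uparrow\infty}\Big\|L^{-\frac d2-2}\sum_xJ(\tfrac xL)\phi^{Q_L}_x-L^{-\frac d2}\sum_x\zeta(\tfrac xL)f^{Q_L}_x\Big\|_2\lesssim\|(-\triangle_D)^{-1}J-\zeta\|_{L^2(D)}.\]
The density of $C_c^\infty(D)$ in $L^2(D)$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.

\bibitem{BF} L.~Balents and D.~S. Fisher. Large-$N$ expansion of $(4-\e)$-dimensional oriented manifolds in random media. \emph{Phys. Rev. B} 48, 1993.

\bibitem{BBM} G.~Ben~Arous, P.~Bourgade, and B.~McKenna. Landscape complexity beyond invariance and the elastic manifold. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem{BK} G.~Ben~Arous and P.~Kivimae. The free energy of the elastic manifold. Preprint, 2024.

\bibitem{Bolthausen} E.~Bolthausen. On the central limit theorem for stationary mixing random fields. \emph{Ann. Probab.} 10, 1982.

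\bibitem{Dario} P.~Dario. Convergence to the thermodynamic limit for random-field random surfaces. arXiv:2105.03940.

\bibitem{DHP} P.~Dario, M.~Harel, and R.~Peled. Random-field random surfaces. arXiv:2101.02199.

\bibitem{DEHP} B.~Dembin, D.~Elboim, D.~Hadas, and R.~Peled. Minimal surfaces in random environment. arXiv:2401.06768.

\bibitem{DEP} B.~Dembin, D.~Elboim, and R.~Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.

\bibitem{DGO} M.~Duerinckx, A.~Gloria, and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{DO} M.~Duerinckx and F.~Otto. Higher-order pathwise theory of fluctuations in stochastic homogenization. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8, 2020.

\bibitem{EL} K.~B. Efetov and A.~I. Larkin. Charge-density wave in a random potential. \emph{Sov. Phys. JETP} 45, 1977.

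\bibitem{Fisher} D.~S. Fisher. Interface fluctuations in disordered systems: $5-\e$ expansion and failure of dimensional reduction. \emph{Phys. Rev. Lett.} 56, 1986.

\bibitem{GK} Y.~Gu and T.~Komorowski. Another look at the Bal\'azs--Quastel--Sepp\"al\"ainen theorem. \emph{Trans. Amer. Math. Soc.} 376, 2023.

\bibitem{Larkin} A.~I. Larkin. Effect of inhomogeneities on the structure of the mixed state of superconductors. \emph{Sov. Phys. JETP} 31, 1970.

\bibitem{LeD} P.~Le~Doussal. Exact results and open questions in first principle functional RG. arXiv:0809.1192.

\bibitem{LW} P.~Le~Doussal and K.~J. Wiese. First-principles derivation of static avalanche-size distributions. \emph{Phys. Rev. E} 85, 2012.

\bibitem{MP} M.~M\'ezard and G.~Parisi. Replica field theory for random manifolds. \emph{J. Phys. I France} 1, 1991.

\bibitem{Moser} J.~Moser. Minimal solutions of variational problems on a torus. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3, 1986.

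\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.

\bibitem{Newman} C.~M. Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74, 1980.

\bibitem{SVBO} U.~Schulz, J.~Villain, E.~Br\'ezin, and H.~Orland. Thermal fluctuations in some random field models. \emph{J. Stat. Phys.} 51, 1988.

\bibitem{Thoma} E.~Thoma. Thermodynamic and scaling limits of the non-Gaussian membrane model. arXiv:2112.07584.

\bibitem{Topkis} D.~M. Topkis. Minimizing a submodular function on a lattice. \emph{Oper. Res.} 26, 1978.

\bibitem{Wiese} K.~J. Wiese. Theory and experiments for disordered elastic manifolds, depinning, avalanches, and sandpiles. arXiv:2102.01215.

\end{thebibliography}

\end{document}
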